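# Twisted supergravity with interactions: the Costello–Li and Raghavendran–Saberi–Williams conjectures

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the holomorphic twists of classical type IIB and eleven-dimensional supergravity to all orders in the fields, on flat space and on Calabi–Yau fivefolds. Twisted IIB supergravity is minimal BCOV theory with three potentials adjoined. Twisted eleven-dimensional supergravity is the $E(5|10)$ theory of Raghavendran, Saberi and Williams. On flat space the latter equivalence also respects the BV symplectic structure.

## 1. Introduction

Hahner, Raghavendran, Saberi and Williams [HRSW] describe conformal supergravity as a formal moduli problem and find infinite-dimensional Lie superalgebras in its twists. Their results are kinematical. The corresponding question for dynamical supergravity is the subject of two conjectures, on which much of twisted holography rests.

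* Costello and Li [CL] conjectured that twisted type IIB supergravity on $\mathbb C^5$, or on a Calabi–Yau fivefold, is minimal BCOV (Kodaira–Spencer) theory.
* Raghavendran, Saberi and Williams [RSW] constructed an interacting theory on $\mathbb C^5\times\mathbb R$ and conjectured that it is the minimal twist of eleven-dimensional supergravity.

**Previous results.** Saberi and Williams [SW] computed both twists in the free limit on flat space. They found that some BCOV fields must be replaced by potentials. Hahner and Saberi [HS] twisted Cederwall's interacting pure spinor action in eleven dimensions. They identify that action with supergravity through an expected uniqueness property, and the comparison of their twist with [RSW] is listed as open in [KSSV, §1.2]. The latter paper announces a linearized result for ten-dimensional $\mathcal N=1$ supergravity. Minimal models of the conjectural theories were computed in [RSW] and [RY]. To my knowledge, neither conjecture had been proved with interactions.

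**New results.** We prove both conjectures for the interacting classical theories, the first with the necessary potentials included. We start from the usual component-field theories.

The proof has three steps. We compute the cohomology of the twisted theory from the 256 physical polarizations. We show that this cohomology admits essentially one $L_\infty$ structure compatible with supersymmetry. General covariance then reconstructs the field theory from that algebra.

The first step uses the totalized grading of [HRSW], and the second is a prolongation argument in the spirit of that paper. The third adapts the parent formulation of Barnich and Grigoriev [BG].

## 2. The theories and the theorems

### 2.1 Supergravity

We consider complexified eleven-dimensional supergravity [CJS] ($d=11$) and type IIB supergravity [Sch, HW] ($d=10$, with the local $U(1)$ gauge-fixed). Both are taken in the vielbein formulation. Let $V$ be the space of translations and $S$ the 32-dimensional space of supercharges.

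A local BRST differential $s$ exists by [H], and by [KLS] for theories given by field equations. Its Taylor coefficients $\ell_n$ at flat space make $\mathcal L=C^\infty(\mathbb R^d)\otimes L$ a local $L_\infty$ algebra, with $L$ finite-dimensional. Write $h$ for the cohomological degree: gauge parameters have $h=0$, fields $h=1$, and equations $h=2$. Let $\mathfrak L=\mathbb C[x]\otimes L$ be the polynomial sections.

We use only the following standard properties. The theorems hold for every formulation that has them.

**(S1) Free limit.** The complex $(\mathcal L,\ell_1)$ is the sum of the usual free-field complexes, with the self-dual four-form described by $\Omega^0\to\dots\to\Omega^4\to\Omega^5_-$. In particular, once a null derivative is inverted, it reduces to the wave operator on 256 polarizations, in degrees $h=1,2$. This is light-cone gauge.

**(S2) Symmetry.** The brackets commute with $V$ and $\mathrm{Spin}(d)$. They preserve the scaling weight $w$, which is $2$ on coordinates, $0$ on constant bosonic fields and $1$ on constant fermionic fields. In IIB they also preserve the $U(1)$ charge $r$, which is $\pm1$ on $S$.

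**(S3) Covariance.** Diffeomorphism and Lorentz ghosts enter $s$ only through their geometric action. For such a parameter $a$, the operator $\ell_2(a,-)$ is the linear part of that action, and $\ell_n(a,\dots)=0$ for $n\geq3$.

**(S4) Supersymmetry.** The cohomology of $\mathfrak L$ at $h=0$ is the super Poincaré algebra, with $S$ represented by constant ghosts.

### 2.2 The twist

Use coordinates $z_1,\dots,z_5$, together with a real coordinate $u$ when $d=11$. Let $m_1,\dots,m_5$ be the torus weights, with $m_i(z_j)=\delta_{ij}$, and put $q=\sum m_i$. Let $Q_0$ be the pure spinor of weight $(\frac12,\dots,\frac12)$.

The twisting supercharge is $Q=Q_0$ in eleven dimensions. In IIB it is $Q=Q_0\otimes v$, with $0\ne v\in\mathbb C^2$.

For $n\geq2$, the element $\ell_n(Q,\dots,Q)$ is a constant ghost with $q\geq5$, so it vanishes. Thus $Q$ is a Maurer–Cartan element. Following [CL], twisted supergravity is the $\mathbb Z/2$-graded local $L_\infty$ algebra $\mathcal L^Q$ with brackets
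$$\ell_n^Q=\sum_k\frac1{k!}\,\ell_{n+k}(Q,\dots,Q,-).$$

### 2.3 The holomorphic models

**Eleven dimensions.** The theory $\mathcal R_g$ of [RSW, §1] has fields $\mu,\nu,\gamma,\beta$. They are forms in $d\bar z,du$, valued respectively in $(1,0)$-vector fields, functions, $(1,0)$-forms and functions. With $D=\bar\partial+d_u$, its BV action is
$$\int d^5z\,\Big(\beta D\nu+\gamma\cdot D\mu+\beta\operatorname{div}\mu+\tfrac12\gamma\cdot[\mu,\mu]+\beta\,\mu(\nu)\Big)+\frac g6\int e^\nu\gamma\,\partial(e^\nu\gamma)\,\partial(e^\nu\gamma).$$

**Type IIB.** Write Dolbeault polyvector fields $\mathrm{PV}$ using odd variables $\xi^i$, and put $\Delta=\sum\partial_{z_i}\partial_{\xi^i}$. BCOV theory has a field $\mu\in\mathrm{PV}[[t]]$, with differential defined by
$$(s+\bar\partial+t\Delta)\exp(\mu/t)=0.$$
The Costello–Li coordinate $\alpha$ is the part of $t(\exp(\mu/t)-1)$ with nonnegative powers of $t$, up to sign conventions [CL2]. In this coordinate all nonlinear terms lie in $t^0\Delta(\mathrm{PV})$. Hence $\mathcal B=\bigoplus_{m+k\leq4}t^m\mathrm{PV}^k$ is an $L_\infty$ subalgebra. This is *minimal BCOV theory*.

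Put $e_T=\sum dz_i\,\xi^i$. For $j=1,2,3$, define the differential form
$$\Pi_j=\text{coefficient of }t^{-j-1}\text{ in }\int d^5\xi\,\exp\big((\mu+e_T)/t\big).$$
These are components of Barannikov's period map [Ba]. The operator $s+d+t\Delta$ kills the exponential, so $(s+d)\Pi_j=0$.

Define $\widehat{\mathcal B}$ by adjoining to $\mathcal B$ three potentials $C_j\in\Omega^\bullet(\mathbb R^{10})$, with
$$(s+d)C_j=\Pi_j.$$
Thus $\widehat{\mathcal B}$ is a central extension of $\mathcal B$ by three de Rham complexes, each resolving the constant sheaf.

### 2.4 Statements

A *local equivalence* is an $L_\infty$ morphism given by constant-coefficient polydifferential operators, whose linear term is a homotopy equivalence through differential operators.

**Theorem A.** *In eleven dimensions there are $g\neq0$ and a local equivalence $F:\mathcal L^Q\to\mathcal R_g$. The BV symplectic forms satisfy $F^*\omega_{\mathcal R}=\omega_{\mathcal L}+s\eta$ for a closed local two-form $\eta$.*

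**Theorem B.** *In type IIB, for every $v\neq0$, there is a local equivalence $\mathcal L^Q\to\widehat{\mathcal B}$.*

**Theorem C.** *Let $X$ be a Kähler fivefold with a parallel holomorphic volume form. Twisted supergravity on $X\times\mathbb R$, respectively $X$, is connected to $\mathcal R_g$, respectively $\widehat{\mathcal B}$, by quasi-isomorphisms of sheaves of $\mathbb Z/2$-graded $L_\infty$ algebras.*

These are classical, perturbative statements. Theorems B and C identify the full field equations and gauge structure, and make no claim about a pairing.

Theorem A restricts to fields independent of one direction. So the corresponding twists of type IIA supergravity are the dimensional reductions computed in [RSW].

## 3. Gradings

In IIB we take $v=v_+$, of charge $r=1$, until §6.3. Put $T=\langle\partial_{z_i}\rangle$. The space $[Q,S]$ is spanned by the remaining translations $\partial_{\bar z_i}$ and $\partial_u$.

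From now on, *degree* means $|a|=h-w$. Since $w(Q)=-1$, we have $|Q|=1$. Thus $\mathfrak L^Q$ is a $\mathbb Z$-graded $L_\infty$ algebra, with $|x|=-2$ and $|V|=2$. It is bounded above and finite-dimensional in each degree.

The last ghost of a $p$-form has degree $p+1$. Its antifield, absent for the self-dual form, has degree $-p-2$. These give the extreme degrees of $L$:
$$6-d\leq|L|\leq5.\tag{1}$$

The following weights vanish on $Q$, so the twisted brackets preserve them:
$$d=11:\quad\sigma=\frac{5w+2q}6;\qquad\quad\text{IIB}:\quad\sigma=\frac{7w+2q+2r}8,\quad\kappa=\frac{2q-w-6r}8.$$
Put $\delta=|\cdot|+\sigma$. Then $\ell_n^Q$ has $\delta$-degree $2-n$, and $\delta(z_i)=\kappa(z_i)=0$. We give $dx$ the weights of $x$ and degree $-1$.

The polynomial sections of the models carry the same gradings.

* In $\mathcal R_g$, constant $\mu,\nu,\gamma,\beta$ have degrees $2,1,3,4$ and $\delta=0,1,0,-1$.
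* In $\widehat{\mathcal B}$, the triple $(|\cdot|,\delta,\kappa)$ is $(3-k-2m,\ m,\ k+m-1)$ on $t^m\xi^k$, and $(2j-1,\ 1-j,\ 4-j)$ on constant $C_j$.

Unless stated otherwise, all maps are homogeneous and $SL_5$-equivariant.

## 4. The cohomology

Let $\Omega^j_{\rm cl}$ denote the closed holomorphic polynomial $j$-forms on $\mathbb C^5$.

**Proposition 1.** *The cohomology $H$ of $\mathfrak L^Q$ is*
$$d=11:\quad\Omega^4_{\rm cl}\oplus\Omega^2_{\rm cl}\oplus\mathbb Cc_2;\qquad\quad\text{IIB}:\quad\bigoplus_{j=1}^5\Omega^j_{\rm cl}\oplus\langle c_1,c_2,c_3\rangle.$$
*The summand $\Omega^j_{\rm cl}$ has $\delta=0$. Its constant forms have degree $n_j=j/2$ for $d=11$, and $n_j=j-2$ in IIB. The class $c_j$ is invariant under $SL_5$ and $T$, with degree $n_j+j+1$ and $\delta=1-j$. In IIB both $\Omega^j_{\rm cl}$ and $c_j$ have $\kappa=4-j$. Modulo the $c_j$, the space $T$ acts by differentiation.*

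*Proof.* The graded dual $K$ of $\mathfrak L^Q$ is a finite free dg module over $P=\operatorname{Sym}V$. Let $U=\operatorname{Spec}P\setminus0$ be the space of nonzero momenta.

*Step 1: the cohomology sheaf on $U$.* By (S1), the untwisted cohomology on $U$ is a rank 256 vector bundle $\mathcal E$ on the null cone, in the single degree $h=1$. By (S4), the supertranslation algebra acts on it.

The truncations $\mathfrak L^{h<n}\oplus(\ker\ell_1)^{h=n}$ are preserved by $\ell_1^Q$. Hence the cohomology sheaf of $K|_U$ is $\mathcal H=H(\mathcal E,Q)$. It is killed by $[Q,S]$, so it is a coherent sheaf on $Y=T^*\setminus0$. As $SL_5$ acts transitively on $Y$, it is a homogeneous vector bundle.

Let $p\in Y$ be the momentum of the plane wave $e^{z_1}$, and let $W=\mathcal E_p^*$ be its space of polarizations. The form $[\epsilon,\epsilon'](p)$ is nondegenerate on the 16-dimensional space $S'=\{m_1=-\frac12\}$. Its radical is $\{m_1=\frac12\}$.

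Since $\dim W=2^8$, the space $W$ is the irreducible Clifford module of $S'$. An element of the radical squares to zero and anticommutes with $S'$, so it acts by zero. In particular, $Q$ vanishes on $\mathcal E|_Y$.

Let $\mathcal O$ be the completed local ring of the cone at $p$. In it, $Y$ is cut out by the regular parameters
$$f_a=\partial_{\bar z_2},\dots,\partial_{\bar z_5}\quad(\text{and }\partial_u\text{ if }d=11).$$
Choose weight vectors $\epsilon_a\in S'$ with $[Q,\epsilon_a]=f_a$. They anticommute, because their brackets would have $q\leq-3$.

The completed stalk $\widehat{\mathcal E}$ is therefore a dg module over the Koszul algebra $\mathcal O\otimes\Lambda[\epsilon_a]$. The Clifford module $\mathcal E_p$ is free over $\Lambda[\epsilon_a]$. By Nakayama's lemma and a rank count, $\widehat{\mathcal E}$ is free over the Koszul algebra.

For the ideal $J=(f_a,\epsilon_a)$, each $J^n/J^{n+1}$ with $n\geq1$ is contractible. Thus $\widehat{\mathcal E}\to\widehat{\mathcal E}/J\widehat{\mathcal E}$ is a quasi-isomorphism, and its target has zero differential. We obtain
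$$\mathcal H_p^*=\bigcap_a\ker(\epsilon_a|_W).$$

*Step 2: identifying the bundle.* Put $I=\langle\epsilon_a\rangle$, $q'=m_2+\dots+m_5$ and $\mathbb C^4=\langle z_2,\dots,z_5\rangle$. The algebra $\mathfrak{so}(d-2)$ and the charge $r$ are traceless on $W$, so they act through the spin representation of $\mathfrak{so}(S')$. The joint kernel is therefore the spinor module of $I^\perp/I$, shifted by half the total weight of $I$.

* For $d=11$, the $\epsilon_a$ have $q'=-1,-1,-1,-1,-2$, and $I^\perp/I=\Lambda^2\mathbb C^4$ has $q'=0$. We get $\Lambda^{j-1}\mathbb C^4$ for $j=2,4$, with $q'=-3$ and opposite parities.
* In IIB, the $\epsilon_a$ have $(q',r)=(-1,-1)$, and $I^\perp/I=\mathbb C^4_{(-1,1)}\oplus(\mathbb C^4)^*_{(1,-1)}$. We get $\Lambda^{j-1}\mathbb C^4$ for $1\leq j\leq5$, with $(q',r)=(1-j,\ j-5)$.

The weight $w-2m_1$ vanishes on $z_1$ and on $S'$, so it is a scalar on $W$. It is zero on transverse gravitons, hence on all of $W$. Substituting $h=1$ and $w=2m_1$ gives $\delta=0$ on every summand, and $\kappa=4-j$ in IIB.

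The summands are separated by parity or by $\kappa$, and each is $SL_4$-irreducible. So the unipotent radical of the stabilizer of $p$ acts trivially on them. The same representations occur on the closed plane waves $e^{z_1}dz_1\wedge\Lambda^{j-1}\mathbb C^4$. Thus $\mathcal H$ is the sum of the sheaves associated with the duals of the $\Omega^j_{\rm cl}$.

To find $n_j$, evaluate the grading $|\cdot|+2m_1-q'/2$, which vanishes on $z_1$, in both descriptions:
$$1-q'/2=n_j+2-(j-1)/2.$$
This gives the stated values.

*Step 3: extension across zero momentum.* We have $H^0(U,\mathcal O_U)=P$. The only other cohomology is $H^{d-1}$, in internal degrees at most $-2d$. By (1), the cone of $K\to R\Gamma(U,K)$ has cohomology in degrees at most
$$(d-6)-2d+(d-1)=-7.$$
Also by (1), $K$ vanishes below degree $-5$. Hence $H(K)$ is exactly the part of $\mathbb H(U,K)$ in degrees at least $-5$.

By the Koszul complex, the $j$th summand of $\mathcal H$ is the pullback of $\Omega^{j-1}_{\mathbb P^4}$. Its group $H^i(\mathbb P^4,\Omega^{j-1}(m))$ contributes in total degree $-n_j+2(m-j)+i$. By Bott's formula [Bo], the nonzero groups are:

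* $i=0$, $m\geq j$, which together form the dual of $\Omega^j_{\rm cl}$;
* $i=j-1$, $m=0$, a trivial representation in total degree $-(n_j+j+1)$;
* $i=4$, $m\leq j-6$, in total degrees at most $-n_j-8\leq-7$.

Consider the spectral sequence $H^i(Y,\mathcal H)\Rightarrow\mathbb H(U,K)$. It has no term in total degree $-6$, and no term with $i\geq2$ in total degree above $-5$. So no differential meets the range of degrees at least $-5$. Dualizing this range gives the proposition. The statement about $T$ follows because the edge map to $H^0(Y,\mathcal H)$ is $P$-linear. ∎

**Lemma 2.** *The constant vector fields identify $H^2$ with $T$. Bracketing with them is differentiation, and $T\subset[H^1,H^1]$.*

*Proof.* By (S3), constant vector fields are cocycles and act by differentiation. Elements of $T$ act nontrivially on $H$, so their classes are nonzero. They fill $H^2$ by Proposition 1.

The subalgebra $\mathfrak t=\mathfrak L^{h<0}\oplus(\ker\ell_1)^{h=0}$ contains $Q$ and surjects onto the super Poincaré algebra $\mathfrak p$. The cohomology of the kernel consists of constant scalar ghosts. Therefore the Lie map $H(\mathfrak t^Q)\to H(\mathfrak p,\operatorname{ad}Q)$ is bijective on nontrivial $SL_5$-isotypic components.

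For $d=11$, take the supercharges with $q=-\frac12$. In IIB, take those with $(q,r)=(\frac12,-1)$ or $(-\frac32,1)$. They commute with $Q$, and their brackets span $T$. Lift them to $H(\mathfrak t^Q)$ and map them to $H$. ∎

## 5. The interactions are forced

Let $\mathfrak e=\Omega^4_{\rm cl}\oplus\Omega^2_{\rm cl}$ be the polynomial form of Kac's superalgebra $E(5|10)$. Its even part is the divergence-free vector fields, acting by Lie derivative, and its odd bracket is the wedge product. Let $\tau^i$ and $\theta_{ij}$ be the Chevalley–Eilenberg coordinates dual to its constant vector fields and constant two-forms.

Let $\mathfrak s=\bigoplus_{j=1}^5\Omega^j_{\rm cl}$ be the divergence-free holomorphic polyvector fields of rank $k=5-j\leq4$, with the Schouten bracket.

Write $y_j$ for the coordinate dual to $c_j$. Define central extensions $\widehat{\mathfrak e}$ and $\widehat{\mathfrak s}$ respectively by
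$$sy_2=\lambda_2\varphi,\quad\varphi=\tau^i\tau^j\theta_{ij};\qquad\quad sy_j=\frac{\lambda_j}{(j+1)!}\int d^5\xi\ \mu^{j+1}\big|_{z=0}\quad(j=1,2,3).\tag{2}$$

**Proposition 3.** *An $L_\infty$ algebra with the gradings of §3, satisfying the conclusions of Proposition 1 and Lemma 2, has minimal model (2) for some constants $\lambda_j$.*

*Proof.* Take an equivariant minimal model on $H$. Since $\delta\leq0$ on $H$, the only operation with values in $\mathfrak h=H^{\delta=0}$ is a Lie bracket on $\mathfrak h$.

*Eleven dimensions.* The bracket is $T$-invariant, so it is determined by its values at $z=0$. These are its components landing in degrees $2$ and $1$. Apart from differentiation, there are two such components:
$$\operatorname{Sym}^2\mathfrak h^1\to T,\qquad\mathfrak h^0\otimes\mathfrak h^1\to\mathfrak h^1.$$
Here $\mathfrak h^1=\Lambda^2T^*$ and $\mathfrak h^0=\mathfrak{sl}_5$, so each map is unique up to a scalar.

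The first scalar is nonzero by Lemma 2, and we normalize it by rescaling the odd part. The Jacobi identity on $\mathfrak h^0\otimes\mathfrak h^1\otimes\mathfrak h^1$ then fixes the second. Thus $\mathfrak h=\mathfrak e$.

A bracket $[a,c_2]$ would define an invariant functional on $\mathfrak{sl}_5$, so it vanishes. The only remaining operation allowed by $\delta$ is $\ell_3:\mathfrak e^{\otimes3}\to\mathbb Cc_2$. Its input degrees sum to $5$, so they are $2,2,1$. Invariance makes it a multiple of $\varphi$.

*Type IIB: the Lie bracket.* Let $\mathfrak s_{k,a}$ be the part of $\mathfrak s$ of rank $k$ and polynomial degree $a$. It is irreducible, and for distinct $k$ these representations coincide only between $k=0$ and $k=4$.

The equivariant operators $\operatorname{ad}1$ and $\operatorname{ad}c_1$ change $\kappa$ by $-1$ and $3$, so both vanish. Hence $\mathfrak h/\mathbb Cc_1$ is a Lie algebra on the space $\mathfrak s$. Its bracket has bidegree $(-1,-1)$ in $(k,a)$.

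The operator $A_i=\operatorname{ad}z_i$ commutes with $T$, so it is determined by its values on constants. Therefore $A_i=\rho_k\,\partial/\partial\xi^i$ in rank $k$, for scalars $\rho_k$. Lemma 2 gives $\rho_2\neq0$.

Put $B_j=\operatorname{ad}(\xi^1\xi^j)$. For $i,j\geq2$,
$$[A_i,B_j]=\pm\rho_2\,\delta_{ij}\,\partial_{z_1}.$$
Successive commutators of $A_2A_3A_4A_5$ with $B_2,\dots,B_5$ give $\pm\rho_2^4\partial_{z_1}^4\neq0$. Hence $\rho_1\rho_2\rho_3\rho_4\neq0$.

After rescaling the summands with $k\neq1$, the bracket agrees with the Schouten bracket whenever one argument is $1$, $z_i$ or $\xi^i$. For any other homogeneous pair, induction on total polynomial degree shows that the difference of the two brackets is killed by every $\partial_{z_i}$ and $\partial_{\xi^i}$. That difference has positive polynomial degree, so it is zero.

*Type IIB: the extension.* Recombine the three gradings so that a coordinate dual to $\mathfrak s_{k,a}$ has tridegree $(1,k,a)$. Then $y_j$ has tridegree $(j,4,-1)$ and $s$ has tridegree $(1,1,1)$. Thus $sy_j$ has tridegree $(j+1,5,0)$ and is at most linear in the $y_i$.

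Let $b$ be the even coordinate dual to $1$. The invariant cochains on $\mathfrak s$ of tridegree $(m+2,1,1)$ are the multiples of $b^m\,sb$. So the terms of $sy_j$ involving a $y_i$ are multiples of $y_ib^m\,sb$, with $i<j$. Remove them, in order of increasing $j$, by adding multiples of $y_ib^{m+1}$ to $y_j$.

Now $sy_j$ depends only on $\mu|_{z=0}$. Put $n=j+1$. By $SL_5$-invariance, its polarization is
$$\sum_{k_1+\dots+k_n=5,\ k_a\leq4}c(k)\int d^5\xi\ \mu_1^{(k_1)}\cdots\mu_n^{(k_n)},$$
where $\mu^{(k)}$ denotes the part of rank $k$. The terms of $s^2y_j=0$ containing the coordinate dual to $z_1$ say that this functional is invariant under $\partial/\partial\xi^1$.

Test that invariance on monomials of ranks $k_1,\dots,k_n\le4$ summing to $6$. Put $\xi^1$ in slots $a$ and $a'$, and let every other variable occur once. This gives $c(k-\mathbf 1_a)=c(k-\mathbf 1_{a'})$, where $\mathbf 1_a$ is the $a$th unit vector. These moves connect all the allowed indices. So $c$ is constant, which is (2). ∎

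## 6. Reconstructing the field theory

### 6.1 Locality

Call a complex of $V$-modules *cofree* if its underlying module is $\mathbb C[x]\otimes N$, with $N$ bounded above and finite-dimensional in each degree.

**Lemma 4.** *A $V$-equivariant quasi-isomorphism of cofree complexes is a $V$-equivariant homotopy equivalence. If $A$ is joined to a cofree $C$ by a zigzag of $V$-equivariant $L_\infty$ quasi-isomorphisms, there is such a quasi-isomorphism $A\to C$.*

*Proof.* The dual of $C$ is free and bounded below over $P$, whose generators have degree $2$. Split off the contractible summand determined by the constant part of its differential. In the remainder, the differential of each generator involves only generators of lower degree, so the remainder is semifree. Hence $\operatorname{Hom}_V(-,C)$ preserves quasi-isomorphisms. This gives the first claim.

Equivariant morphisms $B\to C$ are the Maurer–Cartan elements of the convolution algebra $\operatorname{Hom}_V(\operatorname{Sym}^{>0}(B[1]),C)$, which is complete for the arity filtration. A quasi-isomorphism $B\to B'$ induces a filtered quasi-isomorphism of these algebras. By the Goldman–Millson theorem [DR], it induces a bijection on homotopy classes of Maurer–Cartan elements. Apply this along the zigzag, starting from the identity of $C$. ∎

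When the spaces $N$ are finite-dimensional, a homogeneous $V$-equivariant multilinear map is a constant-coefficient polydifferential operator. Homogeneity bounds its order. Identities between such operators can be checked on polynomials. So a zigzag between the polynomial sections of two of our theories gives a local equivalence.

### 6.2 The parent algebra

Let $\Omega=\mathbb C[x,dx]$. Given a Maurer–Cartan element $e\in\Lambda^{>0}V^*\otimes A$, let $\operatorname{Par}(A,e)$ be $\Omega\otimes A$ twisted by $e$, with $V$ acting only on $\Omega$.

Evaluation at $x=dx=0$ is a quasi-isomorphism to $A$. To see this, filter by polynomial degree in $x,dx$. The filtration is finite in each degree because $A$ is bounded above, and the Poincaré lemma applies.

Take $A=\mathfrak L^Q$, with its own coordinates renamed $x'$. By (S3), the tautological element $e\in V^*\otimes V$ is Maurer–Cartan. With the appropriate sign, twisting by $e$ only subtracts $dx^a\,\partial/\partial x'^a$ from the differential. Therefore $f\mapsto f(x+x')$ is a strict $V$-equivariant morphism to $\operatorname{Par}(\mathfrak L^Q,e)$. It is a section of evaluation, hence a quasi-isomorphism.

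Let $G:\mathfrak L^Q\to H$ be a quasi-isomorphism to the minimal model (2). The one-form part of $G_*e$ is the tautological element $e_T\in T^*\otimes T$.

Its $n$-form part takes values in $H^{n+1}$. For $n\geq2$, this space is spanned by the $c_j$ and, in IIB, by $1\in\mathfrak s$. A term $\sum dz_i\,d\bar z_i\otimes1$ has $\kappa=-\frac32$, so it cannot occur. The $c_j$ are not inputs of any bracket, so they do not affect twisting. We obtain a $V$-equivariant quasi-isomorphism
$$\mathfrak L^Q\longrightarrow\operatorname{Par}(H,e_T).\tag{3}$$

Suppose that some $\lambda_j$ vanishes. Then $\Omega\otimes c_j$ is a direct summand of the target complex. Its $V$-invariants have cohomology in degree $|c_j|-d\leq5-d$. By Lemma 4, the same holds for $(\mathfrak L^Q)^V=L$, contradicting (1). So we may rescale every $\lambda_j$ to $1$.

*Eleven dimensions.* Let $\mathfrak r$ be the algebra of holomorphic polynomial sections of $\mathcal R_g$, with $g\neq0$. Its differential consists of the divergence $\mu\mapsto\nu$ and of $\partial:\beta\mapsto\gamma$. Its cohomology is therefore that of Proposition 1.

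Constant vector fields enter its brackets only by differentiation. The bracket of two classes $\gamma,\gamma'$ is a nonzero multiple of $\partial\gamma\wedge\partial\gamma'$. So Proposition 3 applies to $\mathfrak r$.

The constant sections of $\mathcal R_g$ also satisfy (1). Repeat the argument above, with Taylor expansion in $z$ alone. It maps the polynomial sections of $\mathcal R_g$ quasi-isomorphically to $\operatorname{Par}(\mathfrak r,e_T)$, and then to $\operatorname{Par}(\widehat{\mathfrak e},e_T)$ with $\lambda_2=1$. Together with (3) and Lemma 4, this gives the local equivalence in Theorem A.

*Type IIB.* Among the polynomial sections of $\widehat{\mathcal B}$, consider the subalgebra $\mathfrak C$ in which $\alpha=\mu\in\mathbb C[\bar z,d\bar z]\otimes\mathfrak s$ and the $C_j$ are arbitrary. Its inclusion is a quasi-isomorphism, by the Poincaré lemma for $\Delta$. On $\mathfrak C$,
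$$\Pi_j=\frac1{(j+1)!}\int d^5\xi\,(\mu+e_T)^{j+1}.$$
This is (2) twisted by $e_T$. Hence Taylor expansion in $z$, together with $C_j\mapsto C_j\otimes c_j$, is a strict morphism $\mathfrak C\to\operatorname{Par}(\widehat{\mathfrak s},e_T)$. Composing with evaluation shows that it is a quasi-isomorphism. This proves Theorem B for $v=v_+$.

### 6.3 The other IIB supercharges

Let $v_-$ have charge $-1$. The case $v=v_-$ follows by reversing the sign of $r$. It remains to treat $Q+\varepsilon Q'$, where $Q'=Q_0\otimes v_-$ has degree $1$ and $\kappa=\frac32$.

Twist the local equivalence $F:\mathcal L^Q\to\widehat{\mathcal B}$ by $\varepsilon Q'$. Each insertion of $Q'$ raises $\kappa$ and leaves the output degree unchanged. Every degree is finite-dimensional, so all sums are finite. For the same reason, the perturbation series for a contraction of the cone of $F_1$ terminates. The twisted morphism is therefore a local equivalence.

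The element $F_*(\varepsilon Q')$ is constant and $SL_5$-invariant. It has degree $1$, and its components have $\kappa>0$. The only constant invariant of degree $1$ in $\mathcal B$ is $t$, which has $\kappa=0$. So $F_*(\varepsilon Q')$ lies in the potentials, and twisting by it leaves $\widehat{\mathcal B}$ unchanged. This completes the proof of Theorem B. ∎

## 7. The symplectic form

We finish Theorem A by showing that both BV forms lie in a cohomology group of dimension at most one.

Let $Z(A)$ be the complex of closed two-forms on the formal manifold $A[1]$, with differential $s$. Write $\mathrm d$ for the de Rham differential in field space. Translation-invariant closed local two-forms are the $V$-coinvariants of $Z(\mathfrak L^Q)$, that is, densities modulo total derivatives.

In each arity, $Z(\mathfrak L^Q)$ is a summand of a tensor power of $K$, so it is free over $P$. Its coinvariants, multiplied by $d^{11}x$, are therefore computed by the Koszul complex
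$$\big(\Lambda V^*\otimes Z(\mathfrak L^Q),\ s+dx^a\partial_a\big).$$
By (S3), $\partial_a=[s,\iota_a]$, where $\iota_a$ shifts the constant diffeomorphism ghost. Conjugating by $\exp(\pm dx^a\iota_a)$ removes the second term of the differential. Quasi-isomorphisms preserve the cohomology of $Z$, by the arity filtration. So the local cohomology is
$$\Lambda V^*\otimes H(Z(\widehat{\mathfrak e})).\tag{4}$$
The group $SL_5$ acts trivially on the second factor, because its action is inner.

Give a coordinate dual to $a$ the bidegree $(1-\delta(a),-\sigma(a))$, and give $\mathrm d$ the bidegree $(1,0)$. Then $\tau$, $\theta$ and $y=y_2$ have bidegrees $(1,2)$, $(1,1)$ and $(2,5)$. The coordinates of bidegree $(1,0)$ form the adjoint representation, and all others have bidegree $(1,n)$ with $n<0$. The coordinates $\tau,y$ are odd and $\theta$ is even. The forms $dz,d\bar z,du$ have bidegrees $(1,2)$, $(\frac13,\frac43)$, $(\frac23,\frac53)$.

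The supergravity form pairs components whose $(h,w,q)$ sum to $(3,4,0)$. Their $(\delta,\sigma)$ therefore sum to $(\frac73,\frac{10}3)$. The same holds in $\mathcal R_g$, which pairs $\mu$ with $\gamma\,d^5\bar z\,du$ and $\nu$ with $\beta\,d^5\bar z\,du$. Including $d^{11}x$, both forms give invariant classes of bidegree $(9,15)$ in (4).

Put $\varpi=\sum dz_i\,d\bar z_i$. The invariants of $\Lambda V^*$ with integral bidegree are spanned by
$$1,\quad\varpi\,du,\quad\varpi^3,\quad\varpi^4du,\quad d^5z.$$
The complementary bidegrees are $(9,15)$, $(7,10)$, $(5,5)$, $(3,0)$ and $(4,5)$.

A two-form with $m$ factors $y$ or $\mathrm dy$, and $n$ other factors, has bidegree $(2+2m+n,\ 5m+n')$ with $n'\leq2n$. Every invariant closed two-form is $\mathrm d$ of an invariant one-form. Put $\chi=\tau^i\tau^j\mathrm d\theta_{ij}$ and $\Theta=\tau^1\cdots\tau^5$. The complete list is then:

| Bidegree | Invariant closed two-forms |
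|---|---|
| $(9,15)$ | $\mathrm dy\,\mathrm d\Theta,\quad\mathrm dy\,\mathrm d(y\varphi)$ |
| $(7,10)$ | $\mathrm dy\,\mathrm d\varphi,\quad\mathrm d(y\chi)$ |
| $(5,5)$ | $\mathrm d\chi$ |
| $(3,0)$, $(4,5)$ | none |

The form $s\,\mathrm d\chi$ contains a nonzero multiple of $\mathrm d\tau^i(\theta\wedge\theta)^j\mathrm d\theta_{ij}$. So $\mathrm d\chi$ is not a cocycle. Neither is $\mathrm d(y\chi)$, whose differential contains $\pm y\,s\,\mathrm d\chi$.

The form $\mathrm dy\,\mathrm d\varphi$ is a multiple of $s((\mathrm dy)^2)$, so it is exact. Finally,
$$s\big(\mathrm dy\,\mathrm d(y\varphi)\big)=\pm3\,\varphi\,\mathrm dy\,\mathrm d\varphi\neq0.$$
So the invariant part of (4) in bidegree $(9,15)$ has dimension at most one.

Neither $\omega_{\mathcal L}$ nor $F^*\omega_{\mathcal R}$ is exact. Indeed, their constant terms define homotopy equivalences from $\mathcal L^Q$ to its shifted dual, and $\mathcal L^Q$ is not contractible. Their classes therefore differ by a nonzero scalar. Rescaling $\gamma$ and $\beta$ together absorbs that scalar into $g$. This proves Theorem A. ∎

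## 8. Calabi–Yau backgrounds

We prove Theorem C by Gelfand–Kazhdan descent. Let $M=X\times\mathbb R$ or $X$. Let $\mathcal F$ be its $SU(5)$ frame bundle and $\Gamma$ the Levi-Civita connection form. Complete all algebras with respect to degree.

*Step 1: a minimal model that descends.* The Killing rotations $a\in\mathfrak{sl}_5\subset\mathfrak L^Q$ enter the brackets only through their action. We can choose $G:\mathfrak L^Q\to H$ so that $G_n(a,\dots)=0$ for $n\geq2$.

To do so, choose an equivariant contraction whose cohomology representatives include $\mathfrak{sl}_5$. On the symmetric coalgebra, the perturbation formula [Be] is $G=\pi(1+s'\eta)^{-1}$. Here $\pi$ is the projection, $s'$ is the nonlinear part of the differential, and $\eta$ is the symmetrized homotopy.

Multiplication by $a$ graded-commutes with $\pi$ and $\eta$. Its commutator with $s'$ is the action of $a$, which also commutes with them. Since $\eta^2=\pi\eta=0$, multiplication by $a$ commutes with $G$, as required. The coordinate changes in §5 preserve this property. The same construction applies to $\mathfrak r$.

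Now let $A$ be one of these algebras. Let $\mathsf m\in\Omega(\mathcal F)\widehat\otimes A$ be a Maurer–Cartan element equal to $\Gamma$ plus a basic form. Basic forms, with brackets twisted by $\mathsf m$, give a sheaf of $L_\infty$ algebras $\operatorname{Par}_M(A,\mathsf m)$. The chosen $G$ induces morphisms of these sheaves.

*Step 2: the background.* Normal coordinates and radially parallel frames identify jets of supergravity fields with the bundle associated to $\mathfrak L$. Define $\mathsf m$ as the sum of three terms:

* the canonical flat connection on jets, valued in diffeomorphism and Lorentz parameters;
* the jet of the background vielbein minus the flat vielbein;
* in IIB, the element $\varepsilon Q'$ of §6.3.

By (S3), the Maurer–Cartan equation for $\mathsf m$ in $\mathfrak L^Q$ has three components. They say that the background solves the field equations, that its jet is horizontal, and that the connection is flat. So $\mathsf m$ is Maurer–Cartan. The sheaf $\operatorname{Par}_M(\mathfrak L^Q,\mathsf m)$ is the de Rham complex of the jet bundle, which resolves twisted supergravity on $M$.

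The usual normal coordinate expansions give $\mathsf m=\Gamma+e+\varepsilon Q'+\mathsf m_R$. Here $e$ is the solder form. The term $\mathsf m_R$ is a universal series in $e$ and covariant derivatives of the Kähler curvature $R$, with a curvature factor in every term.

By rotation and scale covariance, $\mathsf m-\Gamma$ has degree one and $\sigma=\kappa=0$ when its coefficients are graded as follows.

| Coefficient | Degree | $\delta$, $d=11$ | $\delta$, IIB | $\kappa$, IIB |
|---|---|---|---|---|
| $dz$ | $-1$ | $1$ | $1$ | $0$ |
| $d\bar z$ | $-1$ | $1/3$ | $1/2$ | $-1/2$ |
| $du$ | $-1$ | $2/3$ | | |
| $\nabla^i\bar\nabla^jR$ | $4+2i+2j$ | $2(j+1)/3$ | $(j+1)/2$ | $(j+1)/2$ |
| $\varepsilon$ | $0$ | | $1/2$ | $-3/2$ |

Each perturbation term raises form degree, lowers internal degree, or raises $\kappa$ at fixed degree. Hence all twisting series converge, as does the perturbed contraction of the cone of $G_1$. So $G$ induces a quasi-isomorphism to $\operatorname{Par}_M(H,G_*\mathsf m)$.

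*Step 3: computing $G_*\mathsf m$.* Modulo the central $c_j$, the coefficients of $G_*\mathsf m-\Gamma$ have $\delta=1$. The table leaves the following monomials.

* The monomial $dz$ gives $e_T$.
* The monomial $d\bar z\,\nabla^iR$ takes values in divergence-free vector fields of polynomial degree $i+2$.
* The monomials $d\bar z^3$ and $d\bar z\,du$ for $d=11$, and $d\bar z^2$, $\varepsilon\,d\bar z$ and $\varepsilon^2$ in IIB, match no component of $\mathfrak e$ or $\mathfrak s$.
* In IIB, $\varepsilon\nabla^iR$ would take values in $\mathfrak s_{2,i+2}$. This space is traceless with two antisymmetric upper indices, while the two upper indices of $\nabla^iR$ are symmetric. So this term vanishes.
* In IIB, $\nabla^iR\,\nabla^jR$ would take values in $\operatorname{Sym}^{i+j+5}T^*$. An invariant map must contract all four upper indices with one volume tensor. They form two symmetric pairs, so this term vanishes too.

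Thus, up to central terms, $G_*\mathsf m$ is a flat connection $\vartheta=\Gamma+e_T+\vartheta''$. Here $\vartheta''$ is a $(0,1)$-form valued in divergence-free vector fields vanishing to second order. This is a connection of the kind studied by Kapranov [Ka].

On the bundle with fibre $\mathbb C[[z]]$, the leading term of $\vartheta$ is the Koszul differential $-dz_i\,\partial_{z_i}$. So setting $z=dz=0$ is a quasi-isomorphism from its de Rham complex to the complex of forms in $d\bar z,du$. Flat sections are therefore the holomorphic functions on $X$.

The resulting algebra map from holomorphic jets to $\mathbb C[[z]]$ is the identity on cotangent spaces, so it is an isomorphism. It identifies the given volume form with the flat form $d^5z$.

*Step 4: comparison with the models.* By the Dolbeault and Poincaré lemmas, $\mathcal R_g$ is quasi-isomorphic to its subsheaf of holomorphic sections constant in $u$. By Step 3, that subsheaf is resolved by $\operatorname{Par}_M(\mathfrak r,\vartheta)$. The morphism $\mathfrak r\to\widehat{\mathfrak e}$ sends $\vartheta$ to $\vartheta$ plus central terms, because its $n$th component has $\delta$-degree $1-n$.

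In IIB, take the subsheaf of $\widehat{\mathcal B}$ where $\alpha=\mu$ is holomorphic, divergence-free and independent of $t$. The cocycles (2) depend only on values at $z=0$. So this subsheaf maps quasi-isomorphically to both $\widehat{\mathcal B}$ and $\operatorname{Par}_M(\widehat{\mathfrak s},\vartheta)$, exactly as in §6.2.

In both cases, supergravity and its holomorphic model are quasi-isomorphic to $\operatorname{Par}_M(H,\vartheta)$. This proves Theorem C. ∎

## References

[Ba] S. Barannikov, *Quantum periods I*, Int. Math. Res. Not. (2001).

[Be] A. Berglund, *Homological perturbation theory for algebras over operads*, Algebr. Geom. Topol. 14 (2014).

[BG] G. Barnich, M. Grigoriev, *First order parent formulation for generic gauge field theories*, arXiv:1009.0190.

[Bo] R. Bott, *Homogeneous vector bundles*, Ann. of Math. 66 (1957).

[CJS] E. Cremmer, B. Julia, J. Scherk, *Supergravity theory in eleven dimensions*, Phys. Lett. B 76 (1978).

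[CL] K. Costello, S. Li, *Twisted supergravity and its quantization*, arXiv:1606.00365.

[CL2] K. Costello, S. Li, *Quantum BCOV theory on Calabi–Yau manifolds and the higher genus B-model*, arXiv:1201.4501.

[DR] V. Dolgushev, C. Rogers, *A version of the Goldman–Millson theorem for filtered $L_\infty$-algebras*, J. Algebra 430 (2015).

[H] M. Henneaux, *Spacetime locality of the BRST formalism*, Comm. Math. Phys. 140 (1991).

[HRSW] F. Hahner, S. Raghavendran, I. Saberi, B. R. Williams, *Local superconformal algebras*, arXiv preprint (October 2024).

[HS] F. Hahner, I. Saberi, *Eleven-dimensional supergravity as a Calabi–Yau twofold*, arXiv:2304.12371.

[HW] P. Howe, P. West, *The complete $N=2$, $d=10$ supergravity*, Nucl. Phys. B 238 (1984).

[Ka] M. Kapranov, *Rozansky–Witten invariants via Atiyah classes*, Compositio Math. 115 (1999).

[KLS] D. Kaparulin, S. Lyakhovich, A. Sharapov, *Local BRST cohomology in (non-)Lagrangian field theory*, arXiv:1106.4252.

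[KSSV] J. Kupka, I. Saberi, C. Strickland-Constable, F. Valach, *Kodaira–Spencer theory for Courant algebroids*, arXiv:2602.04658.

[RSW] S. Raghavendran, I. Saberi, B. R. Williams, *Twisted eleven-dimensional supergravity*, arXiv:2111.03049.

[RY] S. Raghavendran, P. Yoo, *Minimal models for minimal BCOV theories*, arXiv:2410.11837.

[Sch] J. Schwarz, *Covariant field equations of chiral $N=2$, $D=10$ supergravity*, Nucl. Phys. B 226 (1983).

[SW] I. Saberi, B. R. Williams, *Twisting pure spinor superfields, with applications to supergravity*, arXiv:2106.15639.
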